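\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}\newcommand{\fo}{\mathfrak o}\newcommand{\fq}{\mathfrak q}
\newcommand{\bD}{\mathbf D}\newcommand{\bth}{\boldsymbol\theta}\newcommand{\bF}{\mathbf F}
\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Sel}{Sel}
\newtheorem*{theorem}{Theorem}\newtheorem*{claim}{Claim}
\newtheorem{lemma}{Lemma}\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem*{remark}{Remark}

\begin{document}
\title{Equivariant Iwasawa theory of elliptic curves in $p$-extensions}
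\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
The congruences of [RW1] are the arithmetic input to Ritter and Weiss' proof [RW2] of the
non-commutative main conjecture for totally real fields with $\mu=0$ (see also [Kak]). Here we
prove the corresponding conjecture for elliptic curves without complex multiplication, in a class
of $p$-extensions of $\Q$ in which every finite $p$-group occurs.

Throughout, $E/\Q$ is a semistable elliptic curve with conductor $N$ and real N\'eron period
$\Omega_E$, and $p\ge5$ is a prime. We also fix an auxiliary imaginary quadratic field $K$, write
$E^K$ for the twist of $E$ by $K$, and assume:
\begin{enumerate}
\item[(H1)] $p\nmid N$ and $a_p\not\equiv0,\pm1\bmod p$; the representation on $E[p]$ is
surjective, and is ramified at every prime dividing $N$;
\item[(H2)] $p$ splits in $K$, the discriminant of $K$ is prime to $2N$, and the number of prime
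divisors of $N$ inert in $K$ is odd;
\item[(H3)] the Selmer groups of $E$ and $E^K$ over the cyclotomic $\Z_p$-extension $\Q_\infty$
have $\mu=0$.
\end{enumerate}
(H3) is a case of a conjecture of Greenberg. For given $E$ and $K$ it holds at all large ordinary
$p$, by work of Geng and Zhai (see [PT, Corollary 5]).

Set $\Ga=G(\Q_\infty/\Q)$ and $\La=\Z_p[[\Ga]]=\Z_p[[T]]$, and identify $\mathbb C$ with
$\mathbb C_p$. We write $\La_\cO=\cO[[\Ga]]$, where $\cO$ is a finite unramified extension of
$\Z_p$ which is enlarged when necessary. Let $L/\Q$ be a Galois extension whose group $G$ is a
finite $p$-group. We require that the primes in its ramification set $S$ are prime to $pN$ and
split in $K$. Denote by
\begin{enumerate}
\item[] $X_S$ the Pontryagin dual of the $p^\infty$-Selmer group of $E$ over $L\Q_\infty$, with no
condition at $S$,
\item[] $M$ a square matrix over $\La[G]$ presenting $X_S$ (see \S1),
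\item[] $\alpha$ the unit root of $X^2-a_pX+p$, and $\mathfrak g$ the Gauss sum.
\end{enumerate}
For a representation $\rho$ of $G$, let $\cL_S(\rho)$ be the bounded power series whose value at
each character $\kappa\ne1$ of $\Ga$ of conductor $p^n$ is
\[
\det\bigl(\alpha\rho(\Fr_p)\bigr)^{-n}\,\mathfrak g(\kappa^{-1})^{\dim\rho}\,
L_S(E,\rho\otimes\kappa,1)\big/\Omega_E^{\dim\rho}\,.
\]
It exists because $\rho$ is a sum of monomial representations. Frobenius elements are arithmetic,
and $\sim$ means equality up to a unit.

\begin{theorem}
\begin{enumerate}
\item[a)] For every representation $\rho$ of $G$ the series $\cL_S(\rho)$ is integral, and
$\cL_S(\rho)\sim\det\rho(M)$.
\item[b)] If the decomposition groups of the primes in $S$ are abelian, there is a single unit
$z\in\La_\cO[G]^\times$ such that
\[\cL_S(\rho)=\det\rho(zM)\quad\text{for all }\rho\,.\]
\end{enumerate}
\end{theorem}

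Part a) is the main conjecture for the Artin twist of $E$ by $\rho$. At $T=0$ it gives:
\emph{$L(E,\rho,1)\neq0$ if and only if the $\rho$-part of $\Sel_{p^\infty}(E/L)$ is finite.}
In b), the class of $zM$ in $K_1$ of the canonical Ore localization of $\cO[[G\times\Ga]]$
interpolates the twisted $L$-values and has boundary $[X_S\otimes\cO]$. This is the main conjecture
of [CFKSV] and [FK] for $E$ and $L\Q_\infty/\Q$, in its $S$-truncated form and with no assertion of
uniqueness.

The commutative main conjecture is due to Kato [Kat] and Skinner--Urban [SU] (see also [BCS]).
Non-commutative cases are known for curves with complex multiplication [BV]. Without it there are
numerical verifications [DD] and weak forms of the predicted congruences [DW]. In contrast to the
totally real case, even the abelian main conjectures over the subfields $F$ of $L$ are missing,
since no cyclotomic Euler system is available over a general $F$.

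What is available is Wan's divisibility [Wa] for $E$ over $FK$. It concerns the trivial character
only. So it sees a character $\chi$ only through the product over all Galois conjugates of $\chi$,
and sees $E$ only together with $E^K$. Our main task is to take this product apart. We deform $\chi$
in a tamely ramified family in which the relevant factor of the Selmer determinant is irreducible,
and recognize that factor by an Euler factor in its reduction modulo $p$.

The limits over auxiliary primes are of Taylor--Wiles type; they appear with Kolyvagin primes in
[Sw] and with modular symbols in [KN]. The Selmer computations at these primes follow [MR] and
[Ku]. The reduction of b) to abelian subquotients is the strategy of Burns and Kato, and of [RW2].

After the preparations in \S1, we show in \S2 that the Theorem follows from an abelian statement
$(\star)$. The non-abelian congruences come from an embedding problem rather than from
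$q$-expansions. In \S3 Wan's theorem gives the product formula and an integral period relation.
Conjugate characters are separated in \S4, and $E$ is separated from $E^K$ in \S5.

\section{Selmer determinants and abelian $L$-functions}

Let $\cG$ be the Galois group of the maximal pro-$p$ extension of $\Q$ that ramifies only at primes
which are prime to $pN$ and split in $K$. Call its finite subextensions $F$ \emph{admissible}, and
write $\cG_F\le\cG$ for the corresponding subgroups. Such an $F$ is totally real and is reached from
$\Q$ by cyclic steps of degree $p$, so $E$ is modular over $F$. A \emph{character of $F$} is a
character of $\cG_F$ of finite order. From now on $S$ is any finite set of primes of the permitted
kind containing the ramification at hand. Every object attached to $E$ has an analogue for $E^K$,
marked by a superscript $K$.

Given a homomorphism $\Psi$ from $\cG_F$ to a finite $p$-group $A$, let $C_S$ be the Selmer complex
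of $T_pE\otimes\La[A]$ with the ordinary condition at $p$, no condition at $S$, and the unramified
condition elsewhere [Ne]. By (H1) these conditions are perfect, commute with change of coefficients,
and are self-dual outside $S$. The residual complex has $H^0=H^3=0$ and Euler characteristic $0$.
Hence $C_S$ is given by a square matrix, placed in degrees $1$ and $2$, whose size is the dimension
of the residual $H^1$. For $F=\Q$ and $A=G$ this is the matrix $M$; the cokernel of the dual map is
$X_S$.

For abelian $A$ let $D_S(F,\Psi)\in\La[A]$ be the determinant, and $D_S(F,\chi)$ its value at a
character $\chi$. We drop $S$ when it is empty. Adding an unramified prime $v$ to $S$ extends $C_S$
by the complex with matrix $1-Nv^{-1}\Fr_v$. Thus, with $\gamma_v\in\Ga$ the Frobenius at $v$,
\begin{equation}\label{euler}
D_{S\cup v}\sim P_v\,D_S\,,\qquad
P_v=1-Nv^{-1}a_v\Psi(v)\gamma_v+Nv^{-1}(\Psi(v)\gamma_v)^2\,.
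\end{equation}
The factor $P_v$ has $\mu=0$ and is the same for $E$ and $E^K$.

On the analytic side set $\cL_S(F,\chi)=\cL_S(\ind\chi)$, with the evident meaning when $S$ is a set
of primes of $F$. These series also satisfy \eqref{euler}. Let $d=[F:\Q]$, and let $\Omega_F^\pm$ be
the totally even and totally odd periods of the base change form, normalized by the $p$-integral
compactly supported cohomology of the Hilbert modular variety. Modular symbols ([Ma], [Di2]) provide
$\theta_S(F,\Psi)\in\La[A]$ with
\begin{equation}\label{theta}
\theta_S(F,\chi)=c_F\,\varepsilon(\chi)\,\cL_S(F,\chi)\,,\qquad
c_F=\Omega_E^d/\Omega_F^+\,,\quad c_F^K=\Omega_{E^K}^d/\Omega_F^-\,.
\end{equation}
Here $\varepsilon$ is a unit of $\La_\cO[A]$, made of Gauss sums at primes away from $p$ and group
elements.\footnote{After division by its tame Gauss sum, the modular element of tame level $S$ has
the factor $Nv\,P_v-(Nv-1)$ at characters unramified at $v\in S$. Adding the elements of lower level,
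multiplied by the norm elements of the omitted groups $(\fo_F/v)^\times$, turns this factor into
$Nv\,P_v$.}

If $F'/F$ is cyclic of degree $p$ and unramified outside $S$, and $\chi$ is a character of $F$, then
Shapiro's lemma gives
\begin{equation}\label{kida}
D_S(F',\chi)\sim\prod_{\eta\in\widehat{G(F'/F)}}D_S(F,\chi\eta)\equiv D_S(F,\chi)^p
\mod(1-\zeta_p)\,.
\end{equation}
By \eqref{theta} the same holds for $\cL_S$, provided $c_F$ is a unit.

Call a prime $v$ \emph{neutral} if it is of the permitted kind and $\Fr_v=-1$ on $E[p]$. Then $P_v$
is a unit and the local cohomology at $v$ vanishes, so we leave neutral primes out of the notation.

\begin{lemma}\label{GW}
Let $\Sigma$ be a finite set of primes of an admissible field $F$, containing those above $pN$. Let
local characters $\psi_v:G_{F_v}\to\Z/p^n$ be given for $v\in\Sigma$. Let $\mathcal P$ be a set of
primes such that any $a\in F^\times$ which is a $p^n$-th power at almost all $v\in\mathcal P$ is a
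$p^n$-th power. Then some $\psi:G_F\to\Z/p^n$, unramified outside $\Sigma\cup\mathcal P$, has the
components $\psi_v$. One may take for $\mathcal P$ the set of neutral primes.
\end{lemma}

\begin{proof}
Allow ramification at a finite set $\mathcal P_0\subset\mathcal P\setminus\Sigma$. By Poitou--Tate
duality it suffices that no non-trivial class in $F^\times/p^n$ is unramified outside $\Sigma$ and
trivial at $\mathcal P_0$. Only finitely many classes are unramified outside $\Sigma$, so this holds
for large $\mathcal P_0$.

By (H1) the image of Galois on $T_pE$ contains the perfect group $SL_2(\Z_p)$. So $-1$ is induced by
an automorphism which is trivial on any given solvable extension. By Chebotarev's theorem, an $a$
which is a $p^n$-th power at almost all neutral primes is then one in $FK(\mu_{p^n})$. It is one in
$F$ because $p$ is odd.
\end{proof}

\section{A sufficient condition for the non-abelian main conjecture}

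\begin{proposition}\label{suff}
The Theorem holds if, for all admissible $F$ and all $\Psi:\cG_F\to A$ with $A$ abelian,
\[
(\star)\qquad\chi\longmapsto\cL_S(F,\chi)/D_S(F,\chi)\ \text{ is defined and is given by a unit of }
\La_\cO[A]\,.
\]
\end{proposition}

Part a) is immediate from $(\star)$, as the irreducible representations of $G$ are monomial. For b)
we need two lemmas. Let $G_\ell$, for $\ell\in S$, be decomposition groups in $G$. They are abelian
by hypothesis, and they generate $G$. Call a class function \emph{elementary} if it is a finite sum
of functions $\ind_H\phi$, with $H$ an open subgroup and $\phi:H^\ab\to\Z_p$ locally constant.

\begin{lemma}\label{group}
There is a finite $p$-group $\tilde G$ with a surjection $\tilde G\to G$, split over each $G_\ell$,
such that every $\Z_p$-valued class function of $G$ is elementary on $\tilde G$.
\end{lemma}

\begin{proof}
Let $\cF$ be the free pro-$p$ product of the $G_\ell$. It suffices to prove the assertion for $\cF$,
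since the finitely many functions involved factor through a finite quotient. By Mackey's formula the
elementary functions form a $\Z_p$-algebra with $1$.

\begin{claim}
If $1\ne a\in\cF$ and $U$ is a conjugation-stable neighbourhood of $a$, then some elementary $f$ has
support in $U$ and $f(a)=1$.
\end{claim}

Granting this, the idempotent $\lim f^{(p-1)p^n}$ lies in the finite $\Z_p$-algebra $\Z_p[f]$, so it
is elementary. By compactness the characteristic function of each non-trivial class of $G$ is
elementary. Subtracting these from $1$ deals with the trivial class.

For the Claim we use the Kurosh theorem for open subgroups. We also use that a torsion element
$\neq1$ of $\cF$ lies in a conjugate of some $G_\ell$, and that this conjugate is its centralizer
[RZ, \S9.1].

We first show that the centralizer $Z$ of $a$ is abelian and is a free factor of an open subgroup
$H_0$. This is clear if $a$ is torsion. Otherwise $Z$ is torsion-free. The torsion elements $\ne1$
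form a compact set, so all small open $H_0\supseteq Z$ are torsion-free, hence free. Then $Z$ is free
with non-trivial centre, so $Z\simeq\Z_p$. For small $H_0$ a generator of $Z$ lies outside the
Frattini subgroup of $H_0$, and so belongs to a basis.

Take an open $H$ with $Z\subseteq H\subseteq H_0$ and put $B=[H,H]H^{p^k}$. As $Z$ is abelian, $B$
shrinks to $1$ when $H$ shrinks to $Z$ and $k$ grows. We may therefore assume that $aB\subseteq U$,
that $a\notin Z^{p^k}$, and that $g^{-1}ag\in aB$ forces $g\in H_0$.

Suppose that $g\in H_0\setminus H$ and $g^{-1}ag\in H$. In the Kurosh decomposition of $H\le H_0$,
this element is conjugate into a factor other than $Z$. The retraction $H\to Z$ kills it, so it is
not in $aB$. Thus $f=\ind_H1_{aB}$ has $f(a)=1$.
\end{proof}

\begin{lemma}\label{embed}
The map $\cG\to G$ lifts to a homomorphism $\cG\to\tilde G$.
\end{lemma}

\begin{proof}
We follow Scholz and Reichardt [Se, \S2.1]. Factor $\tilde G\to G$ into central steps
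$G_{i+1}\to G_i$ of order $p$. We construct $\phi_i:\cG\to G_i$ whose restriction to every local
Galois group lifts to $\tilde G$. For $G_0=G$ this holds by Lemma \ref{group}.

Given $\phi_i$, fix such local lifts, unramified wherever $\phi_i$ is. The Hasse principle for
$H^2(\Q,\Z/p)$ gives a lift $G_\Q\to G_{i+1}$ of $\phi_i$. At the primes where it ramifies, and at
those dividing $pN$, it differs from the fixed local lifts by characters with values in $\Z/p$.

Correct it by Lemma \ref{GW}, with $\mathcal P$ the set of primes that split completely in
$L_iK(\mu_{|\tilde G|})$, where $L_i$ is cut out by $\phi_i$. This set qualifies: that field has
nilpotent Galois group, so it contains no irrational $\sqrt[p]a$ with $a\in\Q^\times$ not a $p$-th
power. At a newly ramified prime $\ell$ the local image lies in $\Z/p$. Since
$\ell\equiv1\bmod|\tilde G|$, the local character lifts to a cyclic subgroup of $\tilde G$.
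\end{proof}

\begin{proof}[Proof of Proposition \ref{suff}]
Put $u(\rho)=\cL_S(\rho)/\det\rho(M)$. Let $\Det$ be the group of functions $\rho\mapsto\det\rho(z)$
with $z\in\La_\cO[G]^\times$. We must show $u\in\Det$.

Define $\tilde u$ in the same way for $\cG\to\tilde G$ and a larger $S$. On representations of $G$
it agrees with $u$ modulo $\Det$, by the description of $C_{S\cup v}$ in \S1. By Mackey's formula and
$(\star)$, for each $H\le\tilde G$ the function $\chi\mapsto\tilde u(\ind_H\chi)$ is given by a unit
$u_H$ of $\La_\cO[H^\ab]$.

Extend $\rho\mapsto\log\tilde u(\rho)$ to a linear form $b$ on class functions. It takes
$\Z_p$-valued functions into $\cO[1/p][[T]]$. Let $\varphi$ act as Frobenius on $\cO$ and as the
$p$-th power on $\Ga$. Write $f^{(p)}(g)=f(g^p)$ and set
\[t(f)=b(f)-p^{-1}\varphi\,b(f^{(p)})\,.\]
Let $t_H$ be the analogous form attached to $u_H$. It is the integral logarithm of $u_H$, so it takes
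$\Z_p$-valued functions on $H^\ab$ into $\La_\cO$.

We show that $t(f)\in\La_\cO$ for $f=\ind_H\phi$. A point of $\tilde G/H$ fixed by $g^p$ lies in a
$g$-orbit of length $1$ or $p$. Hence
\[
f^{(p)}=\ind_H(\phi^{(p)})+p\,f_1\,,\qquad f_1(g)=\sum\phi(h^{-1}g^ph)\,,
\]
where $hH$ runs over one point from each $g$-orbit of length $p$. Therefore
$t(f)=t_H(\phi)-\varphi\,b(f_1)$.

Consider a $p$-cycle $c$ in the symmetric group on $\tilde G/H$, and a point $hH$ in its support. The
group $V\le\tilde G$ of elements commuting with $c$ acts on the support through powers of $c$, say by
$\epsilon:V\to\Z/p$. Put $\phi_c(g)=\phi(h^{-1}g^ph)$ if $\epsilon(g)=1$, and $\phi_c(g)=0$
otherwise. Then $f_1=\sum\ind_V\phi_c$, summed over the $\tilde G$-orbits of cycles $c$.

If $\epsilon(g)=1$, then $g^p$ represents the transfer of $g$ to $\ker\epsilon\subseteq hHh^{-1}$. So
$\phi_c$ is a function on $V^\ab$. Moreover $\phi_c^{(p)}=0$, whence
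$b(\ind_V\phi_c)=t_V(\phi_c)\in\La_\cO$. This proves $t(f)\in\La_\cO$.

By Lemma \ref{group}, $t$ is integral on the class functions of $G$. An integral form is the
integral logarithm of a unit of $\La_\cO[G]$ as soon as this is true of its image for $G^\ab$. This
is [Ol, Theorem 6.6], on passing to the limit over the finite quotients of $\Ga$. Hence $u$ is
congruent modulo $\Det$ to a function $w$ whose form $t$ vanishes. Then $w(1)$ lies in the kernel
$\mu(\cO)\times\Ga$ of the integral logarithm of $\La_\cO$, so we may assume $w(1)=1$.

For $w$ we have $b(f)=p^{-k}\varphi^kb(f^{(p^k)})$, and this is $0$ for large $k$ because $f^{(p^k)}$
is constant. So each $w(\rho)$ is a root of unity. Modulo the maximal ideal,
$w(\ind_H\chi)\equiv w(\ind_H1)$, and $w(\ind_H1)\equiv w(\ind_V1)^p$ if $[V:H]=p$. Thus all
$w(\rho)$ have $p$-power order. Galois equivariance over $\cO$ then gives
$w(\check\rho)=w(\rho)^{-1}$ for the contragredient $\check\rho$.

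Let $\#$ be inversion on $\Ga$. It remains to show that
\begin{equation}\label{fe}
\rho\longmapsto u(\rho)/u(\check\rho)^\#\quad\text{lies in }\Det\,.
\end{equation}
Indeed, then $w^2\in\Det$, and $w$ has odd order.

For $\ell\in S$ let $\iota$ generate inertia in $G_\ell$, and put
$\beta=1+\iota+\dots+\iota^{\ell-1}$. This is a unit, with value $\ell$ at unramified characters and
$1$ at ramified ones. The local cohomology of $T_pE\otimes\La[G_\ell]$ at $\ell$ has determinant
\[e_\ell=\det(1-\beta^{-1}\Fr_\ell)/\det(1-\Fr_\ell)\,.\]
Global duality identifies the dual of $C_S$ with the complex that is strict at $S$. Hence
$\det\rho(M)/\det\check\rho(M)^\#$ equals $\prod_\ell e_\ell(\rho|G_\ell)$ modulo $\Det$.

The conductor of $\rho$ is prime to $N$. So the complex functional equation gives
\[
\cL_S(\rho)/\cL_S(\check\rho)^\#=\det\rho(\pm g)\prod_\ell e'_\ell(\rho|G_\ell)
\]
for some $g\in G\times\Ga$. Here $e'_\ell$ is multiplicative, and on a character $\chi$ of
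$G_\ell\times\Ga$ it equals
\[
\mathfrak g_\ell(\chi)/\mathfrak g_\ell(\chi^{-1})\ \ (\chi\text{ ramified})\,,\qquad
P_\ell(\chi)/P_\ell(\chi^{-1})=\ell\,\chi(\ell)^2e_\ell(\chi)\ \ (\chi\text{ unramified})\,.
\]
The local Gauss sums $\mathfrak g_\ell(\chi)$, extended by $-\chi(\ell)$ to unramified $\chi$, are
the values of a unit of $\La_\cO[G_\ell]$. With this extension we have, for all $\chi$,
\[e'_\ell(\chi)/e_\ell(\chi)=\chi(\beta)\,\mathfrak g_\ell(\chi)/\mathfrak g_\ell(\chi^{-1})\,.\]
So $e'_\ell/e_\ell$ is a unit of $\La_\cO[G_\ell]$, and \eqref{fe} follows.
\end{proof}

\section{Applying the divisibility of [Wa]}

Let $F$ be admissible of degree $d$. Let $\Omega_F^{\rm can}$ be Hida's canonical period of the base
change form, that is, its Petersson norm divided by its congruence number.

\begin{theorem}[{[Wa, Theorem 3]}]
The series $(\Omega_E\Omega_{E^K})^d\,(\Omega_F^{\rm can})^{-1}\cL(F,1)\cL^K(F,1)$ is integral and
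divides $D(F,1)D^K(F,1)$.
\end{theorem}

This is Wan's result for the CM field $FK$, specialized to weight two and to the cyclotomic line
(compare [BCS, \S\S2--3]). Its hypotheses are satisfied:
\begin{enumerate}
\item[--] $p\ge5$ is unramified in $F$. The primes above $p$, and those ramified in $F/\Q$, split in
$FK$. The extension $FK/F$ ramifies at some finite prime, but not at $N$.
\item[--] The part of the level inert in $FK$ is a squarefree product of an odd number of primes, and
$d$ is odd. The module $E[p]$ ramifies at these primes.
\item[--] The image of $G_F$ on $E[p]$ is $GL_2(\F_p)$, and $[F(\mu_p):F]=p-1$. The base change form
is a minimal lift of $E[p]$, and its bad primes are all of Steinberg type.
\end{enumerate}

\begin{proposition}\label{norm}
Let $F$ be admissible.
\begin{enumerate}
\item[a)] $c_F$ and $c_F^K$ are $p$-adic units.
\item[b)] For each character $\chi$ of $F$, the series $\theta_S(F,\chi)$ and $D_S(F,\chi)$ have
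$\mu=0$ and the same $\lambda$-invariant. The same holds for $E^K$.
\item[c)] $\prod_j(\theta_S\theta_S^K)(F,\chi^j)\sim\prod_j(D_SD_S^K)(F,\chi^j)$, where $\chi^j$
runs over the Galois conjugates of $\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove by induction along cyclic steps that a) holds and that, for both curves, $\cL(F,1)$ and
$D(F,1)$ have $\mu=0$ and equal $\lambda$. For $F=\Q$ the second assertion is (H3) together with the
main conjecture [BCS, Theorem 1.1.2]. For $F\ne\Q$ it follows from both assertions for the preceding
field, by \eqref{kida} and \eqref{euler}. This is the usual argument for Kida's formula [HM].

Since $\theta$ and $\theta^K$ are integral, $c_F$ and $c^K_F$ are now integral. Wan's theorem shows
that $(\Omega_E\Omega_{E^K})^d/\Omega_F^{\rm can}$ is a unit. For a) it remains to see that
$\Omega_F^+\Omega_F^-/\Omega_F^{\rm can}$ is integral.

Localize the middle cohomology of the Hilbert modular variety at the maximal ideal attached to
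$E[p]$. That ideal is not Eisenstein, so modulo torsion we obtain a self-dual lattice. Let
$\delta^\pm$ be the primitive eigenvectors defining $\Omega_F^\pm$. Up to a unit,
$\langle\delta^+,\delta^-\rangle\Omega_F^+\Omega_F^-$ is the Petersson norm (see [Di1]). Choose $h$
in the totally odd part of the lattice with $\langle\delta^+,h\rangle=1$. The congruence number times
the idempotent of the form is an integral Hecke operator, so it sends $h$ into $\Z_p\delta^-$. Hence
$\langle\delta^+,\delta^-\rangle$ divides the congruence number. This proves a).

Part b) follows, because $\chi\equiv1$ modulo the maximal ideal. The two sides of Wan's divisibility
have $\mu=0$ and equal $\lambda$, so they agree up to a unit. For c), divide this equality for the
field cut out by $\chi$ by the one for the field cut out by $\chi^p$ (when $\chi\neq1$).
\end{proof}

\section{Separating conjugate characters}

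Let $\chi$ be a character of $F$, and let $\bF$ be the compositum of $K(E[p^\infty])$ with the normal
closure of the field cut out by $\chi$. The group of $\bF$ over its maximal prosolvable subextension
is $SL_2(\Z_p)$. Fix $\tau\in G_\Q$ inducing
$\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ in this group. The element $-1$ is central
in $G(\bF/\Q)$. So restriction to $G_\bF$ is injective on $H^1$ of each twist of $E$ used below.

We shall twice use the following observation.
\begin{quote}
(B)\quad Let $M(x)$ be a square matrix over $k[[x]]$, $k$ a field, such that $M(0)$ has corank $m$.
Then $\det M(x)$ has order $\ge m$. Equality holds if and only if the map
$M'(0):\ker M(0)\to\operatorname{coker}M(0)$ is bijective.
\end{quote}
For a Selmer complex deformed by a character $(1+x)^\psi$, this map is the cup product with $\psi$.

In this section $S$ is the exact ramification set of $\chi$. Call $\chi$ \emph{marked} if there is a
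prime number $\ell$ such that
\begin{enumerate}
\item[] $\ell$ splits completely in $F$, all primes above it lie in $S$, and $\ell\equiv1$,
$a_\ell\equiv2\bmod p$,
\item[] $p^a:=[\Ga:\overline{\langle\gamma_\ell\rangle}]$ exceeds
$\lambda_0:=\lambda\bigl(D_{S'}(F,1)D^K_{S'}(F,1)\bigr)$, where $S'=\{v\in S:v\nmid\ell\}$.
\end{enumerate}

\begin{proposition}\label{sep}
If $\chi$ is marked, then $\theta_S(F,\chi)$ is divisible by $D_S(F,\chi)$ or by $D_S^K(F,\chi)$.
\end{proposition}

We first construct a family through $\chi$. By the congruence $\chi\equiv1$ and the Euler factors
above $\ell$, both $D_S(F,\chi)$ and $D_S^K(F,\chi)$ have zeros in the open unit disc. At a zero $t$
of either, let $W$ be the corresponding two-dimensional representation over $k=\Q_p(\chi,t)$. Let
$H=H^1(C_S\otimes k)$, of dimension $s\geq1$. Since $\chi$ ramifies at each $v\in S$, we have
$H^0(F_v,W^*(1))=0$. So the dual of $H^2(C_S\otimes k)$ is a subspace $H^*\subseteq H^1(F,W^*(1))$,
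also of dimension $s$.

Each $\sigma\in\tau G_\bF$ defines a linear form $c\mapsto c(\sigma)\in W/(\tau-1)W$ on $H$, and
likewise on $H^*$. For $c\ne0$ the group $c(G_\bF)$ spans $W$. Hence the $\sigma$ with $c(\sigma)=0$
form a set of Haar measure zero. Fix $r$ larger than all the $s$. We can then choose
$\sigma_1,\dots,\sigma_r\in\tau G_\bF$ one after another so that, for each of the finitely many
spaces $H$ and $H^*$, \emph{any $s$ of the $r$ forms are independent}.

For each $n$ choose distinct primes $\fq_1,\dots,\fq_r$ of $F$ outside $S$, split in $K(\mu_{p^n})$.
Choose them so that $\Fr_{\fq_i}\to\sigma_i$ as $n\to\infty$ on $\bF$ and on the fields cut out by
the above classes. Lemma \ref{GW} provides $\psi_0,\dots,\psi_r:\cG_F\to\Z/p^n$ such that
\begin{enumerate}
\item[] $\psi_0$ is unramified at $S$ and at the $\fq_i$, with value $1$ on the Frobenius elements at
the $\fq_i$ and above $\ell$,
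\item[] $\psi_i$, for $i\ge1$, is totally ramified at $\fq_i$ and locally trivial at $S$ and at the
other $\fq_j$,
\end{enumerate}
and all further ramification is neutral.

Put $\fo=\Z_p[\chi]$ and $R=\fo[[T,y,x_1,\dots,x_r]]$. The character
$\chi\,(1+y)^{\psi_0}\prod(1+x_i)^{\psi_i}$ has values in a quotient $R_n$ of $R$, and
$R=\varprojlim R_n$ is compact. The Selmer complexes and the local complexes at the $\fq_i$ have
bounded rank. So we may pass to a subsequence of $n$ along which the complexes, the maps between
them, the elements $\theta$ and the units in \eqref{euler} all converge.

Let $\bD,\bD^K,\bth\in R$ be the limits of $D,D^K,\theta$ for the set
$S\cup\{\fq_1,\dots,\fq_r\}$. The Euler factor at $\fq_i$ tends to $y^2$. So at $x=0$
\begin{equation}\label{slice}
\bD\sim y^{2r}\bD_0(T,y)\,,\qquad\bth\sim y^{2r}\bth_0(T,y)\,,
\end{equation}
where $\bD_0(T,0)\sim D_S(F,\chi)$ and $\bth_0(T,0)\sim\theta_S(F,\chi)$.

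\begin{lemma}\label{irred}
Over any finite extension of $\fo$ we have $\bD=gg'$ with $g$ irreducible, where
$g|_{x=0}\sim y^e\bD_0$ for some $e\ge1$, and $g'|_{x=0}$ is a power of $y$ times a unit. The same
holds for $\bD^K$.
\end{lemma}

\begin{proof}
For $J\subseteq\{1,\dots,r\}$, setting $x_i=0$ for $i\notin J$ turns $\bD$ into $y^{2(r-|J|)}\bD_J$.
Here $\bD_J$ is the determinant of the limit complex $C_J$ for $S\cup\{\fq_i:i\in J\}$. Give $y$
weight $1$ and each $x_i$ weight $2$. The initial form of $\bD$ is then
\[
\sum_J\delta_J\,x_J\,y^{2(r-|J|)}\,,\qquad x_J=\prod_{i\in J}x_i\,,\quad\delta_J\in\fo[[T]]\,,\quad
\delta_\emptyset\sim D_S(F,\chi)\,.
\]
Let $t$ be a zero of $\delta_\emptyset$. We show that
\begin{equation}\label{unif}
\delta_J(t)=0\ \text{ if }|J|<s\,,\qquad\delta_J(t)\ne0\ \text{ if }|J|=s\,.
\end{equation}
Specialize $C_J$ at $T=t$, $y=0$ and $x_i=x$ for $i\in J$. Its determinant is $\delta_J(t)x^{|J|}$
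plus higher terms. Its cohomology $H^i_J$ at $x=0$ sits in an exact sequence
\[
0\to H\to H^1_J\to\bigoplus_{i\in J}H^1_{{\rm sing},i}\to(H^*)^\vee\to H^2_J\to
\bigoplus_{i\in J}H^2_i\to0\,.
\]
The local terms are one-dimensional, and the middle map is dual to evaluation at the $\sigma_i$.
Since $\dim H^1_J\ge s$, (B) gives the first half of \eqref{unif}.

If $|J|=s$, the middle map is bijective, so $H^1_J=H$ and $H^2_J=\bigoplus H^2_i$. Cup product with a
totally ramified character identifies the unramified local $H^1$ with $H^2_i$. So the map in (B) is
$c\mapsto(c(\sigma_i))_{i\in J}$, which is bijective. This proves \eqref{unif}.

It follows that $\Phi=\sum\delta_Jx_J\in\fo[[T]][x]$ is irreducible. First, its coefficients have no
common factor, since $\mu(\delta_\emptyset)=0$ and they have no common zero. Second, as $\Phi$ is
multilinear, two non-constant factors would involve disjoint sets of variables. Let $I$ index the
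variables of one of them. Comparing the terms of lowest degree at a zero $t$, we see from
\eqref{unif} that $|J\cap I|$ is the same for all $J$ with $|J|=s$. This is impossible because
$0<s<r$.

Initial forms are multiplicative. Hence $\bD=gg'$ with $g$ irreducible and with the initial form of
$g'$ equal to a unit times $y^{e'}$, where $e'<2r$. Now use \eqref{slice}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sep}]
Let $\varpi$ be a uniformizer of $\fo$ and $\nu$ the $p$-adic valuation, and put
$P=1-(1+y)\gamma_\ell$. Modulo $\varpi$ the character $\chi$ is trivial, so the $d$ primes above
$\ell$ become unramified, each with Euler factor $P^2$. Thus
\begin{equation}\label{mark}
\bth\equiv P^{2d}\bth'\,,\qquad\bD\bD^K\equiv P^{4d}\bD'\mod\varpi\,.
\end{equation}
Modulo $(\varpi,x)$ we have $\bth'\equiv y^{2r}\bth'_0$ and $\bD'\equiv y^{4r}\bD'_0$, with
$\bth'_0,\bD'_0\in\F_p[[T,y]]$. Here $\bth'_0(T,0)\neq0$, and $\bD'_0(T,0)$ has order $\lambda_0$.

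The ideal $\mathfrak p=(\varpi,P)$ is prime, so it contains an irreducible factor $h$ of $\bth$. For
a $p$-power root of unity $\xi$, let $f^\xi$ be the result of substituting $\xi(1+y)$ for $1+y$ in
$f$.

\begin{claim}
For some $b$, $h$ divides $\bD^*=\prod_{\xi^{p^b}=1}(\bD\bD^K)^\xi$.
\end{claim}

Let $\lambda_1$ be the order in $T$ of $(P^{2d}\bth'_0)(T,0)$, so $\lambda_1\ge2d$. Put
$\epsilon=\nu(\varpi)/4\lambda_1$. Choose $b$ so that $p^b>4r+1$, and so that every $p$-power root of
unity $\xi$ with $\nu(\xi-1)\ge\epsilon$ satisfies $\xi^{p^b}=1$.

Suppose that $h\nmid\bD^*$. As $R_{\mathfrak p}$ has dimension $2$, there is an $f\notin\mathfrak p$
such that $(h,\bD^*)$ contains $f$ times a power of $\varpi$. Now $R/\mathfrak p=\F_p[[T,x]]$. We can
therefore choose $n_1,\dots,n_r\in p^b\Z$ so that $f$ stays non-zero in $\F_p[[T]]$ under
$1+x_i\mapsto\gamma_\ell^{-n_i}$: at each step only finitely many values of $n_i$ are excluded.

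Let $\zeta$ be a root of unity of order $p^m$, with $m$ large. Write $[\zeta]$ for the point
$1+y=\zeta$, $1+x_i=\zeta^{n_i}$, and put $\omega=\nu(\zeta-1)$. Then $\omega\to0$ as $m\to\infty$,
and $\nu(x_i)>(4r+1)\omega$. Choose $t_1$ with $P(t_1,[\zeta])=0$; it has $\nu(t_1)=\omega/p^a$.

By \eqref{mark}, $\bth(T,[\zeta])$ is $(\zeta-1)^{2r}$ times a series of Weierstrass degree
$\lambda_1$. So $h(T,[\zeta])$ is the product of a constant of valuation $\le2r\omega$, a unit, and a
distinguished polynomial of degree $\le\lambda_1$. Since $h\in\mathfrak p$, we have
$\nu(h(t_1,[\zeta]))\ge\nu(\varpi)$. Hence $h(T,[\zeta])$ has a zero $t$ with
$\nu(t-t_1)\ge\epsilon$. In particular $\nu(t)=\omega/p^a$ and $\nu(P(t,[\zeta]))\ge\epsilon$.

Proposition \ref{norm}\,c) passes to the limit at the point $[\zeta]$. So there is a $j$ prime to $p$
such that the conjugate of $\bD\bD^K$ under $\chi\mapsto\chi^j$ vanishes at $(t,[\zeta^j])$. This
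conjugate also satisfies \eqref{mark}. Because $\lambda_0<p^a$,
\[\nu\bigl(\bD'(t,[\zeta^j])\bigr)=4r\omega+\lambda_0\omega/p^a\,,\]
which tends to $0$. Therefore $\nu(P(t,[\zeta^j]))\ge\nu(\varpi)/8d\ge\epsilon$.

Subtracting the two values of $P$ gives $\nu(\zeta^{j-1}-1)\ge\epsilon$, so $j\equiv1\bmod p^{m-b}$.
Thus $\chi^j=\chi$, and $[\zeta^j]$ has the same $x$-coordinates as $[\zeta]$. This means that
$\bD^*(t,[\zeta])=0$. So $f(t,[\zeta])=0$, and hence $\nu(f(t_1,[\zeta]))\ge\epsilon$. But by the
choice of the $n_i$, this valuation is a fixed multiple of $\nu(t_1)$, which tends to $0$. The
contradiction proves the Claim.

Now adjoin $\mu_{p^b}$ to $\fo$, and replace $h$ by an irreducible factor whose reduction is
divisible by $P$. By the Claim, $h$ is the $\xi$-translate of an irreducible factor of $\bD$ or of
$\bD^K$. The two cases are alike, so suppose the first. Translation does not change reductions, and
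the reduction of $g'$ in Lemma \ref{irred} is prime to $P$. So $h\sim g^\xi$.

Setting $x=0$ in $g^\xi\mid\bth$, we find that $(\xi(1+y)-1)^e\,\bD_0^\xi$ divides $y^{2r}\bth_0$.
The element $\xi(1+y)-1$ cannot divide $\bth_0$, since $\bth_0(T,0)$ has $\mu=0$. Hence $\xi=1$. As
$y\nmid\bD_0$, we get $\bD_0\mid\bth_0$. Setting $y=0$ finishes the proof.
\end{proof}

\section{Conclusion of the proof: special Dirichlet characters}

It remains to exclude $E^K$ in Proposition \ref{sep} and to remove the marking. One auxiliary twist
does both. Let $\chi$ be any character of an admissible field $F$. Let $S_0$ be the set of prime
numbers that ramify in the field cut out by $\chi$.

\begin{lemma}\label{special}
For every large $n$ there are a set $J$ of prime numbers, disjoint from $S_0$ and of size bounded
independently of $n$, and a map $\psi:\cG\to\Z/p^n$, with the following properties.
\begin{enumerate}
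\item[a)] $\psi$ is totally ramified at $J$, unramified at $S_0$, and otherwise ramified only at
neutral primes.
\item[b)] $\chi\eta$ is marked for every non-trivial character $\eta$ that factors through $\psi$.
\item[c)] Modulo $(p,T)$, in $\F_p[\Z/p^n]=\F_p[x]/(x^{p^n})$, the element $D_J(\Q,\psi)$ has order
$|J|$, while $D_J^K(\Q,\psi)$ has order $>|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use primes $q$ whose Frobenius agrees with $\tau$ on a large finite subextension of $\bF$. The
local Tate pairing makes $H^1(\Q_q,E[p])$ a hyperbolic plane. One of its two isotropic lines is the
unramified line; call the other \emph{transverse}. If $\psi$ is totally ramified at $q$, then
$\psi\cup H^0$ is a non-zero, ramified, isotropic line. So it is the transverse line, and it is the
kernel of $\psi\cup:H^1\to H^2$.

Let $\Sel(J)$ be the residual Selmer group with the transverse condition at $J$. The residual $H^2$
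of the complex $C_J$ maps onto $\bigoplus_{q\in J}H^2(\Q_q,E[p])$. So (B) shows that $D_J(\Q,\psi)$
has order $\ge|J|$, with equality exactly when $\Sel(J)=0$. For c) we therefore need $\Sel(J)=0$ and
$\Sel^K(J)\ne0$.

By global duality, the Selmer group with no condition at a new prime $q$ localizes onto one of the
two isotropic lines. This gives two cases when $q$ is added to $J$. If some class in $\Sel(J)$ is
non-zero at $q$, the dimension drops by one; otherwise it rises by one. In both cases a class that
vanishes at $q$ survives.

The modules $E[p]$ and $E^K[p]$ are simple and not isomorphic. So for non-zero classes $c$ and $c^K$
the map $(c,c^K):G_\bF\to E[p]\oplus E^K[p]$ is onto. By Chebotarev's theorem we can choose $q$ with
$c$ non-zero and $c^K$ zero at $q$.

Choose a first prime so that $\Sel^K\ne0$ afterwards. Any $q$ will do if $\Sel^K(\emptyset)=0$;
otherwise take one at which some non-zero class vanishes. Then add primes which lower $\dim\Sel$ and
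preserve a non-zero class of $\Sel^K$. This ends with $|J|\le\dim\Sel(\emptyset)+2$.

The last prime $\ell$ can be taken $\equiv1$ modulo a power of $p$ that is arbitrarily large in terms
of $S_0$ and the earlier primes. This gives b). Lemma \ref{GW} provides $\psi$ as in a).
\end{proof}

We now prove $(\star)$. Put $S=S_0\cup J$, and let $\eta$ be a character of order $p^i$, $i\ge1$, that
factors through $\psi$. Kato's divisibility [Kat, Theorem 17.4] for the twist by $\eta$ says that
$D_S(\Q,\eta)$ divides $\cL_S(\Q,\eta)$ after inverting $p$. With Proposition \ref{norm} it gives
$\cL_S(\Q,\eta)\sim D_S(\Q,\eta)$.

Let $\pi=1-\zeta$, where $\zeta$ is a root of unity of order $\max(p,\operatorname{ord}\chi)$. Since
$\chi\equiv1\bmod\pi$, repeated use of \eqref{kida} yields, up to units,
\[
\theta_S(F,\chi\eta)\equiv D_S(\Q,\eta)^d\,,\qquad D_S^K(F,\chi\eta)\equiv D_S^K(\Q,\eta)^d\mod\pi\,.
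\]
Suppose that $D_S^K(F,\chi\eta)$ divides $\theta_S(F,\chi\eta)$. The Euler factors at $S_0$ are common
to both right-hand sides and are not zero divisors modulo $\pi$. Cancel them and set $T=0$. With
$\omega_i=\nu(1-\zeta_{p^i})$, Lemma \ref{special}\,c) then gives a contradiction as soon as
$d(|J|+1)\omega_i<\nu(\pi)$. This inequality holds for $i\ge i_0$, where $i_0$ is independent of $n$.

By Proposition \ref{sep} and Proposition \ref{norm}\,b) we conclude that
\[\theta_S(F,\chi\eta)\sim D_S(F,\chi\eta)\qquad\text{for }i_0\le i\le n\,.\]
Apply Weierstrass preparation to the two sides over the local ring $\Z_p[\chi][\Z/p^n]$. The two
distinguished polynomials agree at all characters of order $\ge p^{i_0}$. So their difference is a
multiple of the product of the cyclotomic polynomials $\Phi_{p^i}(1+x)$, for $i_0\le i\le n$. At
$\eta=1$ they are therefore congruent modulo $p^{n-i_0+1}$.

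Cancel the monic polynomial that comes from the Euler factors above $J$. The distinguished
polynomials of $\theta_{S_0}(F,\chi)$ and $D_{S_0}(F,\chi)$ are then congruent modulo $p^{n-i_0+1}$.
Since $n$ is arbitrary, they are equal.

Finally let $\Psi:\cG_F\to A$ be given, with $A$ abelian. The distinguished polynomials of
$\theta_S(F,\Psi)$ and $D_S(F,\Psi)$ over $\Z_p[A]$ agree at every character, so they are equal. By
\eqref{theta} and Proposition \ref{norm}\,a) this is $(\star)$. Proposition \ref{suff} now gives the
Theorem. \qed

\begin{remark}
For a given semistable $E$, a field $K$ satisfying (H1)--(H3) exists for a set of primes $p$ of
density one. Indeed (H1) holds with density one, by theorems of Serre. Among $m$ independent fields
with the required behaviour at $2N$, one is split at $p$ outside a set of density $2^{-m}$, and (H3)
holds for all of them when $p$ is large.

For such a $p$, every finite $p$-group occurs in b). To see this, run the proof of Lemma \ref{embed}
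from the trivial group. At each step prescribe a Frobenius that generates the central $\Z/p$ at one
more completely split prime. The result is a surjection with cyclic decomposition groups.

The Theorem leaves open b) for non-abelian decomposition groups, where Lemma \ref{group} does not
apply. It also leaves open the case $\mu>0$, and groups $G$ that are not $p$-groups.
\end{remark}

\end{document}
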